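\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\R{{\mathcal R}}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Point spectrum for primitive substitutions]
{Point spectrum of Schr\"odinger operators generated by primitive
substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 47B36; Secondary: 37B10, 81Q10}
\keywords{primitive substitutions, linearly recurrent subshifts,
Schr\"odinger operators, eigenvalues}

\begin{abstract}
The Schr\"odinger operators generated by aperiodic primitive substitutions
have no absolutely continuous spectrum. It is an old question whether they
can have eigenvalues. We show that they can, and that their spectrum can even
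be pure point. For an explicit family of substitutions we find the spectral
type of every element of the subshift when the coupling is large. The same
description holds near the bottom of the spectrum at every positive coupling.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\A^\ZZ$ be the subshift of an aperiodic primitive
substitution, $v:\A\to\RR$ an injective map and $\lambda>0$. Each
$\omega\in\Omega$ defines an operator on $\ell^2(\ZZ)$,
$$
(H_\omega\psi)(x)=\psi(x-1)+\psi(x+1)+\lambda v(\omega(x))\psi(x).
$$
Can $H_\omega$ have an eigenvalue? These operators are the standard
one-dimensional models of quasicrystals. Their spectrum has zero Lebesgue
measure \cite{Le,LTWW}, so the question is whether it is always purely
singular continuous. We refer to the surveys \cite{Da3,DEG} for its history.

The earlier results all go in that direction. Eigenvalues are absent for every
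$\omega$ in Sturmian subshifts \cite{DKL}, in the period doubling subshift
\cite{Da2} and in certain simple Toeplitz subshifts \cite{LQ}. They are absent
for generic $\omega$ if the language has arbitrarily long palindromes
\cite{HKS}, and for almost every $\omega$ if it has a power of exponent larger
than three \cite{Da1}. In the other direction, eigenvalues are known for some
non-primitive substitutions \cite{EG}, and pure point spectrum is known for
some limit-periodic potentials with infinitely many values \cite{Po}. To our
knowledge no eigenvalue was known for a primitive substitution, or for any
linearly recurrent subshift.

In this paper we answer the question with the substitutions
$a\mapsto a12\cdots(\ell-1)$, where $\ell\geq5$ is odd. For an explicit $v$
and large $\lambda$, the spectrum of $H_\omega$ is pure point if $\omega$
satisfies a simple combinatorial condition, and purely singular continuous
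otherwise (Theorem~\ref{main}). The condition holds on an uncountable dense
set of measure zero. It holds, for instance, for the two-sided fixed point of
$a\mapsto a123456$ with the letter $3$ at the origin. For every $\lambda>0$
the same alternative is valid near the bottom of the spectrum
(Theorem~\ref{edge}).

The form of our eigenvalue conditions follows the work of Cortez, Durand, Host
and Maass \cite{CDHM}
on dynamical eigenvalues. They approximate an eigenfunction along nested
Kakutani--Rokhlin partitions and attach a defect to each level. Orthogonality
of the increments forces the defects to be square summable, while summable
defects produce an eigenfunction. The two conditions agree when the defects
can only tend to zero exponentially. We give analogous conditions for solutions of
$H_\omega\psi=E\psi$. Our method is an exact
elimination of sites, a classical type of renormalization for hierarchical
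potentials (compare \cite{KLS,BBG}). The different roles of symmetric and
asymmetric wells in such potentials go back to \cite{JMS}. The new point is
that an asymmetric block drives the hopping term to zero at \emph{every}
energy of the spectrum.

Section~\ref{definitions} describes the subshifts and the elimination of
sites, and Section~\ref{onestep} estimates one elimination at large coupling.
In Section~\ref{conditions} we obtain a necessary and a sufficient condition
for a solution to be square summable, and deduce the main theorem.
Section~\ref{examples} contains examples and Section~\ref{anycoupling} treats
arbitrary coupling.

\section{Definitions and background}
\label{definitions}

\subsection{Schr\"odinger operators}

Functions on $\ZZ$ are real valued, and $\|\cdot\|$ is the $\ell^2$ norm. We
use the following result of \cite{Le,LTWW}.

\medskip

{\bf (S1)} If $\Omega$ is the subshift of an aperiodic primitive substitution
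and $v$ is injective, then the spectrum $\Sigma$ of $H_\omega$ does not depend
on $\omega\in\Omega$ and is a Cantor set of zero Lebesgue measure.

\medskip

We call $\psi$ \emph{tempered} if $\|\psi\|_{\ell^2([-R,R])}=O(R)$ as
$R\to\infty$. Let
$\mu_{xy}(F)=\langle\delta_x,1_F(H_\omega)\delta_y\rangle$. The measure
$\mu=\mu_{00}+\mu_{11}$ has the maximal spectral type of $H_\omega$. The next
fact is a form of the classical eigenfunction expansion \cite{Be}.

\medskip

{\bf (S2)} For $\mu$-almost every $E$ the equation $H_\omega\psi=E\psi$ has a
nonzero tempered solution.

\medskip

Indeed, let $K_E(x,y)=(d\mu_{xy}/d\mu)(E)$. For almost every $E$ the functions
$K_E(\cdot,y)$ solve the equation, $K_E(x,y)^2\leq K_E(x,x)K_E(y,y)$, and
$K_E(0,0)+K_E(1,1)=1$. Since $\int K_E(x,x)\,d\mu=1$, the series
$\sum_xK_E(x,x)/(1+x^2)$ converges almost everywhere. So $K_E(\cdot,0)$ or
$K_E(\cdot,1)$ is a suitable solution.

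For real $t\neq0$ and $e$ we put
$$
(J_\omega(t,e)\psi)(x)=t\bigl(\psi(x-1)+\psi(x+1)\bigr)
+\bigl(v(\omega(x))-e\bigr)\psi(x),
$$
so that $H_\omega-E=\lambda J_\omega(1/\lambda,E/\lambda)$. The pair $(t,e)$
is \emph{active} if $J_\omega(t,e)\psi=0$ has a nonzero tempered solution for
some $\omega\in\Omega$. In that case
\begin{equation}
\label{near}
|e-v(q)|\leq2|t|\quad\text{for some }q\in\A .
\end{equation}
For otherwise $|\psi(x)|\leq\eta\max|\psi(x\pm1)|$ for all $x$ and some
$\eta<1$, and iteration gives $\psi=0$.

\subsection{The substitutions and their partitions}

From now on $\ell=2k+1\geq5$, $m=\ell-1$ and $\A=\{1,\dots,m\}$. We set
$$
\zeta(a)=a\,1\,2\cdots m,\qquad
v(a)=v_a=\begin{cases}a&\text{if }a\leq k,\\
a+2\ell&\text{if }a>k.\end{cases}
$$
The substitution $\zeta$ is primitive because $\zeta(a)$ contains every
letter. Let $\Omega$ be its subshift and $L_n=\ell^n$.

Every $\omega\in\Omega$ is a translate of $\zeta(\omega')$ with
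$\omega'\in\Omega$. Thus there is a coset $\Lambda_1$ of $\ell\ZZ$ such that
$\omega(x+i)=i$ for $x\in\Lambda_1$ and $1\leq i\leq m$, and $\omega'$ is the
sequence read along $\Lambda_1$. This coset is unique, since two of them would
prescribe different letters at a site outside both. By iteration we obtain
$$
\ZZ=\Lambda_0\supset\Lambda_1\supset\Lambda_2\supset\cdots,
$$
where $\Lambda_n=\Lambda_n(\omega)$ is a coset of $L_n\ZZ$, the sequence read
along $\Lambda_n$ belongs to $\Omega$, and
\begin{equation}
\label{letters}
\omega(x+iL_n)=i\qquad(x\in\Lambda_{n+1},\ 1\leq i\leq m).
\end{equation}
A period of $\omega$ would preserve every $\Lambda_n$, so $\Omega$ is
aperiodic. The sets $\{\omega:0\in\Lambda_n(\omega),\ \omega(0)=a\}$ are the
bases of the towers of a nested sequence of Kakutani--Rokhlin partitions, with
heights $L_n$.

For $y\in\ZZ$ let $y_n$ be the point of $\Lambda_n$ nearest to $y$. It is
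unique because $L_n$ is odd. As $kL_n+(L_n-1)/2=(L_{n+1}-1)/2$, the point of
$\Lambda_{n+1}$ nearest to $y_n$ is $y_{n+1}$. Hence
\begin{equation}
\label{digits}
y_n=y_{n+1}+d_nL_n,\qquad |d_n|\leq k,
\end{equation}
and $\omega(y_n)\equiv d_n\pmod\ell$ when $d_n\neq0$.

\begin{defi}
Let $\R=\{1,2,\ell-2,\ell-1\}$. We say that $\omega$ is \emph{resonant} if
$\omega(y_n)=\omega(y_{n+1})\in\R$ for infinitely many $n$.
\end{defi}

\begin{lemma}
\label{invariance}
This property does not depend on $y$.
\end{lemma}

\begin{proof}
Let $y<y'$. For large $n$ we have $y'_n-y_n\in\{0,L_n\}$. If $y'_n=y_n$ for
one $n$, the two sequences agree from then on. If not, \eqref{digits} gives
$d_n=k$ and $d'_n=-k$ for large $n$. Then $\omega(y_n)=k$ and
$\omega(y'_n)=k+1$. These two letters are both in $\R$ if $\ell=5$, and both
outside $\R$ if $\ell>5$.
\end{proof}

\subsection{Elimination of sites}

Let $B=B(t,e)$ be the $m\times m$ tridiagonal matrix with diagonal entries
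$v_1-e,\dots,v_m-e$ and off-diagonal entries $t$. It is the restriction of
$J_\omega(t,e)$ to the block between two consecutive points of $\Lambda_1$.
Let $P=\det B$, and let $P_{[i,j]}$ be the principal minor with indices
$i,\dots,j$, equal to $1$ when $j=i-1$. If $P\neq0$, the symmetric matrix
$G=B^{-1}$ is given by
\begin{equation}
\label{green}
G_{ij}=(-t)^{j-i}P_{[1,i-1]}P_{[j+1,m]}/P\qquad(i\leq j).
\end{equation}
In this case we define
\begin{equation}
\label{RG}
t'=-t^2G_{1m}=t^\ell/P,\qquad e'=e+t^2(G_{11}+G_{mm}).
\end{equation}
We also define a function $f$, supported in $(-\ell,\ell)$, by
$$
f(0)=1,\qquad f(i)=-tG_{i1},\qquad f(i-\ell)=-tG_{im}\qquad(1\leq i\leq m).
$$

\begin{lemma}
\label{decimation}
Assume $P\neq0$. Let $\psi$ be a function on $\ZZ$ and $\varphi$ its
restriction to $\Lambda_1$. Then $J_\omega(t,e)\psi$ vanishes outside
$\Lambda_1$ if and only if
$\psi=\sum_{x\in\Lambda_1}\varphi(x)f(\cdot-x)$. When this holds,
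$J_\omega(t,e)\psi$ coincides on $\Lambda_1$ with $J_{\omega'}(t',e')\varphi$.
\end{lemma}

\begin{proof}
The equations at the sites $x+1,\dots,x+m$, with $x\in\Lambda_1$, are
equivalent to
$$
\psi(x+i)=-tG_{i1}\varphi(x)-tG_{im}\varphi(x+\ell)\qquad(1\leq i\leq m).
$$
This is the first assertion. The second follows by inserting these values of
$\psi(x\pm1)$ in $(J_\omega(t,e)\psi)(x)$.
\end{proof}

In particular a solution $\psi$ is nonzero, tempered or square summable exactly
when $\varphi$ is.

\section{One elimination at large coupling}
\label{onestep}

In this section $c>0$ and the implied constants depend only on $\ell$. If
$(t,e)$ is active and $|t|<1/4$, the letter $q$ in \eqref{near} is unique and
$|v_a-e|\geq1/2$ for $a\neq q$. We call $q$ the \emph{letter of} $(t,e)$. We
write $\bar q$ for the integer of $[-k,k]$ congruent to $q$ modulo $\ell$, and
$b=f/\|f\|$.

\begin{prop}
\label{step}
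There is $t_*\in(0,1/4)$ with the following property. If $(t,e)$ is active and
$|t|\leq t_*$, then $P\neq0$, the pair $(t',e')$ is active, and
$$
|t'|\leq|t|/(2\ell).
$$
Moreover, if $q$ and $q'$ are the letters of $(t,e)$ and $(t',e')$, then:
\begin{enumerate}
\item $t'=O(t^2)$, unless $q\in\{k,k+1\}$ and $q'\neq q$;
\item $b(i)=O(t)$ for $i\notin\{0,\bar q\}$;
\item if $q=q'\in\R$, then $b(i)^2\leq1-c$ for all $i$;
\item in every other case there is $j\in\{0,\bar q\}$ such that $b(i)=O(t)$
for all $i\neq j$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $v_{\ell-a}=3\ell-v_a$, the matrix $B(-t,3\ell-e)$ is $-B(t,e)$ with its
indices reversed. The computations for $q>k$ are therefore the mirror image of
those for $q\leq k$. We assume $q\leq k$, so that $\bar q=q$.

Put $P_-=P_{[1,q-1]}$ and $P_+=P_{[q+1,m]}$. As $e=v_q+O(t)$, we have
$$
P_-=\prod_{i<q}(v_i-v_q)+O(t),\qquad P_+=\prod_{i>q}(v_i-v_q)+O(t),
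$$
and both are bounded away from $0$. Define
$$
A=t^q/P_-,\qquad A'=t^{\ell-q}/P_+,\qquad r=|A'/A|.
$$
Then $r=O(t^3)$ if $q<k$. If $q=k$, then $\max_a|v_a-v_k|=2\ell+k$ and
$$
r=|t|\,\frac{(k-1)!}{(2\ell+1)\cdots(2\ell+k)}\,(1+O(t)).
$$
As $k\geq2$, in both cases we get, for small $t$,
\begin{equation}
\label{ratio}
r\,\max_a|v_a-v_q|\leq\frac{|t|}{2\ell+1}\,(1+O(t)).
\end{equation}

\medskip

{\it The matrix $B$ is invertible.} Suppose that $Bw=0$ with $w\neq0$. The
kernel of $B$ is then spanned by $w$, and $w_1w_m\neq0$. Solving $Bw=0$ from
the two ends gives $|w_1|=|w_qA/t|$ and $|w_m|=|w_qA'/t|$, so that
$|w_m/w_1|=r<1$. Let $\psi$ be a tempered solution. Pairing the equations of a
block with $w$ gives $w_1\psi(x)+w_m\psi(x+\ell)=0$ for $x\in\Lambda_1$. A
tempered two-sided geometric sequence whose ratio is not of modulus $1$ is
zero, so $\psi$ vanishes on $\Lambda_1$. Hence $\psi=s_jw$ on the $j$-th block
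for some numbers $s_j$. The equations on $\Lambda_1$ read
$s_{j-1}w_m+s_jw_1=0$, and $\psi=0$ for the same reason. This contradicts the
hypothesis. Thus $P\neq0$, and $(t',e')$ is active by Lemma~\ref{decimation}.

\medskip

{\it The size of $t'$.} Let $\Delta=P/(P_-P_+)$ and
$$
s=t^2\Bigl(\frac{P_{[1,q-2]}}{P_-}+\frac{P_{[q+2,m]}}{P_+}\Bigr),\qquad
g=t^2\Bigl(\frac{P_{[2,q-1]}}{P_-}+\frac{P_{[q+1,m-1]}}{P_+}\Bigr),
$$
where the first quotient in each sum is omitted if $q=1$. Both $s$ and $g$ are
$O(t^2)$. The Schur complement formula at the site $q$, together with
\eqref{RG}, gives
\begin{equation}
\label{schur}
\Delta=v_q-e-s,\qquad t'=\frac{AA'}{\Delta},\qquad e'=e+g+S,
\quad\text{where }S=\frac{A^2+A'^2}{\Delta}.
\end{equation}
In particular $|t'|\leq r|S|$. By \eqref{near} there is a letter $q'$ with
$|e'-v_{q'}|\leq2|t'|$. Therefore
$$
|S-(v_{q'}-v_q)|\leq O(|t|)+2r|S|.
$$
As $r=O(t)$, it follows that $S$ is bounded, and then that
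\begin{equation}
\label{S}
S=v_{q'}-v_q+O(t).
\end{equation}
Now \eqref{ratio} yields $|t'|\leq|t|/(2\ell)$ for small $t$, and $q'$ is the
letter of $(t',e')$. If $q<k$ we have $t'=O(t^3)$. If $q'=q$ we have $S=O(t)$
and so $t'=O(t^2)$. This proves (1).

\medskip

{\it The shape of $f$.} Let $\gamma=A/\Delta$. By \eqref{green},
$$
|f(q)|=|\gamma|,\qquad|f(q-\ell)|=r|\gamma|.
$$
At any other $i$ with $0<|i|<\ell$ we have
$t(f(i-1)+f(i+1))+(v_a-e)f(i)=0$ with $a\neq q$. Hence
$|f(i)|\leq4|t|\,\|f\|$, and (2) follows.

Note that $S=A\gamma(1+r^2)$ and $\Delta=A/\gamma$. If $q'\neq q$, then
$|S|\geq1/2$ by \eqref{S}, while $A=O(t)$. So $|\gamma|\geq c/|t|$, and (4)
holds with $j=q$.

Assume now that $q'=q$. By \eqref{schur}, $S+g-\Delta-s=e'-v_q=O(rS)$.
Dividing by $A$ we obtain
\begin{equation}
\label{gamma}
\gamma\,(1+O(t))-\frac1\gamma=\frac{s-g}{A}.
\end{equation}
If $q\leq2$, then $|A|\geq ct^2$ and the right-hand side is bounded. So
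$\gamma$ and $1/\gamma$ are bounded. As $b(0)^2\leq1/(1+\gamma^2)$ and
$b(q)^2\leq\gamma^2/(1+\gamma^2)$, this proves (3).

If $3\leq q\leq k$, then $A=O(t^3)$ and $s-g=\kappa_qt^2+O(t^3)$, with
$$
\kappa_q=\frac1{v_{q-1}-v_q}+\frac1{v_{q+1}-v_q}
-\frac1{v_1-v_q}-\frac1{v_m-v_q}.
$$
For $q<k$ we have $\kappa_q=\frac1{q-1}-\frac1{v_m-q}>0$. For $q=k$ we have
$\kappa_q<-1+\frac1{2\ell+1}+\frac1{k-1}<0$. Thus \eqref{gamma} gives
$|\gamma|+1/|\gamma|\geq c/|t|$. Either $1/\gamma=O(t)$ or $\gamma=O(t)$, and
(4) holds with $j=q$ or $j=0$ respectively.
\end{proof}

\section{Conditions for an energy to be an eigenvalue}
\label{conditions}

Throughout this section $\omega\in\Omega$, $0<|t_0|\leq t_*$, and $\psi$ is a
nonzero tempered solution of $J_\omega(t_0,e_0)\psi=0$. After a translation,
which is harmless by Lemma~\ref{invariance}, we may assume $\psi(0)\neq0$.
Implied constants may now depend on $\psi$, except in Lemma~\ref{gram}.

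By Proposition~\ref{step} the map \eqref{RG} can be iterated indefinitely. We
denote by $(t_n,e_n)$ the iterates, and by $q_n$, $f_n$, $b_n$ the objects
attached to $(t_n,e_n)$. For $x\in\Lambda_n$ we have
\begin{equation}
\label{leveln}
t_n\bigl(\psi(x-L_n)+\psi(x+L_n)\bigr)
+\bigl(v(\omega(x))-e_n\bigr)\psi(x)=0 .
\end{equation}
The numbers $\varepsilon_n=L_n|t_{n-1}|$, $n\geq1$, satisfy
$\varepsilon_{n+1}\leq\varepsilon_n/2$.

Define $\chi_0=\delta_0$ and $\chi_{n+1}=\sum_if_n(i)\chi_n(\cdot-iL_n)$. The
function $\chi_n$ is supported in $(-L_n,L_n)$. Put
$$
N_n=\|\chi_n\|,\qquad u_n=\chi_n/N_n,\qquad
\rho_n=\langle u_n,u_n(\cdot-L_n)\rangle .
$$
Lemma~\ref{decimation} and induction give the expansion
\begin{equation}
\label{expansion}
\psi=\sum_{x\in\Lambda_n}a_n(x)\,u_n(\cdot-x),\qquad a_n(x)=N_n\psi(x).
\end{equation}
We first check that it is almost orthogonal.

\begin{lemma}
\label{gram}
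If $t_*$ is small enough, then for all $n\geq1$ we have $|\rho_n|\leq1/8$,
$\rho_n=O(t_{n-1})$ and $N_{n+1}=N_n\|f_n\|(1+O(t_{n-1}))$.
\end{lemma}

\begin{proof}
Let $\sigma_j=\langle b_n,b_n(\cdot-j)\rangle$. Two translates of $u_n$ by
distinct multiples of $L_n$ overlap only if the multiples are consecutive.
Hence
\begin{align*}
N_{n+1}^2&=N_n^2\|f_n\|^2(1+2\rho_n\sigma_1),\\
\rho_{n+1}(1+2\rho_n\sigma_1)&=\sigma_\ell+\rho_n(\sigma_{\ell-1}+\sigma_{\ell+1}).
\end{align*}
As $|\bar q_n|\leq k<\ell-1$, Proposition~\ref{step}(2) shows that
$\sigma_j=O(t_n)$ for $j\geq\ell-1$. The lemma follows by induction from
$\rho_0=0$.
\end{proof}

We fix such a value of $t_*$. It depends only on $\ell$.

\begin{lemma}
\label{apriori}
We have $a_n(x)=O(|x|+L_n)$, uniformly in $n$ and $x\in\Lambda_n$. If
$\psi\in\ell^2$, then $|a_n(x)|\leq2\|\psi\|$.
\end{lemma}

\begin{proof}
By \eqref{expansion},
$$
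\langle\psi,u_n(\cdot-x)\rangle
=a_n(x)+\rho_n\bigl(a_n(x-L_n)+a_n(x+L_n)\bigr).
$$
The left-hand side is at most $K(|x|+L_n)$ in modulus, where $K$ depends only
on $\psi$. The number $M=\sup_x|a_n(x)|/(|x|+L_n)$ is finite and satisfies
$M\leq K+4|\rho_n|M$. Thus $M\leq2K$. The second assertion is obtained in the
same way, with $\sup_x|a_n(x)|$ in place of $M$.
\end{proof}

Two consequences will be used. By \eqref{leveln},
\begin{equation}
\label{nonres}
a_n(x)=O(\varepsilon_n)\qquad
\text{if }x\in\Lambda_n,\ |x|\leq2L_n,\ \omega(x)\neq q_n .
\end{equation}
Next, let $x\in\Lambda_n$ with $|x|\leq L_n$. Write $x=x'+dL_n$ with
$x'\in\Lambda_{n+1}$ and $|d|\leq k$, so that $|x'|\leq L_{n+1}$. By
Lemma~\ref{decimation},
$$
\psi(x)=f_n(d)\psi(x')+f_n(d\mp\ell)\psi(x'\pm L_{n+1}),
$$
with the upper signs if $d\geq0$. Since $|d\mp\ell|>k$, we have
$b_n(d\mp\ell)=O(t_n)$. Lemmas~\ref{gram} and~\ref{apriori} then give
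\begin{equation}
\label{recursion}
a_n(x)=b_n(d)\,a_{n+1}(x')+O(\varepsilon_n).
\end{equation}

For $y\in\ZZ$, with $y_n$ and $d_n$ as in \eqref{digits}, we set
$$
\alpha_n=a_n(y_n),\qquad\beta_n=b_n(d_n),\qquad\theta_n=(1-\beta_n^2)^{1/2}.
$$
The functions $\alpha_nu_n(\cdot-y_n)$ play the part of the conditional
expectations in \cite{CDHM}, and $\theta_n$ is the defect at level $n$.

\begin{lemma}
\label{chain}
There exist $y\in\ZZ$ and $c>0$ such that, for all large $n$:
\begin{enumerate}
\item $|y_n|\leq L_n$, $|\alpha_n|\geq c$ and
$\alpha_n=\beta_n\alpha_{n+1}+O(\varepsilon_n)$;
\item $\omega(y_n)=q_n$;
\item $\theta_n\geq c$ if $\omega(y_n)=\omega(y_{n+1})\in\R$, and
$\theta_n=O(t_n)$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $n_0$ so large that the error terms in \eqref{recursion} for
$n\geq n_0$ add up to at most $|\psi(0)|/4$. At the site $0$ the sum
\eqref{expansion} has at most two nonzero terms, and $|u_{n_0}|\leq1$. So there
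is $y\in\Lambda_{n_0}$ with $|y|<L_{n_0}$ and $|a_{n_0}(y)|\geq|\psi(0)|/2$.
For this $y$ we have $y_{n_0}=y$, and $|y_n|\leq L_n$ for $n\geq n_0$. As
$|\beta_n|\leq1$, formula \eqref{recursion} gives
$|\alpha_n|\geq|\psi(0)|/4$ for all $n\geq n_0$. This proves (1), and (2)
follows from \eqref{nonres}.

The first half of (3) is now Proposition~\ref{step}(3). In the other case let
$j$ be given by Proposition~\ref{step}(4). If $d_n\neq j$, then
$\beta_n=O(t_n)$. Since $\alpha_{n+1}=O(L_n)$, this gives
$\alpha_n=O(\varepsilon_n)$, which is impossible for large $n$. Hence $d_n=j$
and $\theta_n^2=\sum_{i\neq j}b_n(i)^2=O(t_n^2)$.
\end{proof}

We keep this choice of $y$ for the rest of the section.

\begin{prop}
\label{necessary}
If $\psi\in\ell^2$, then $\sum_n\theta_n^2<\infty$.
\end{prop}

\begin{proof}
The sequence $(\alpha_n)$ is bounded by Lemma~\ref{apriori}. Squaring the
relation in Lemma~\ref{chain}(1) we get
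$$
\theta_n^2\alpha_{n+1}^2=\alpha_{n+1}^2-\alpha_n^2+O(\varepsilon_n).
$$
The partial sums of the right-hand side are bounded, and
$|\alpha_{n+1}|\geq c$.
\end{proof}

\begin{prop}
\label{sufficient}
If $\sum_n\theta_n<\infty$, then $\psi\in\ell^2$, and
\begin{equation}
\label{tail}
\sum_{|x|>2L_n}\psi(x)^2=O(\varepsilon_n).
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{chain}(3), for large $n$ we have $\theta_n=O(t_n)$, and
$\omega(y_n)=\omega(y_{n+1})\in\R$ does not hold. As $\alpha_{n+1}=O(L_n)$,
Lemma~\ref{chain}(1) gives $|\alpha_{n+1}|-|\alpha_n|=O(\varepsilon_n)$. So
$|\alpha_n|$ has a finite limit $\alpha$, and
$|\alpha_n|=\alpha+O(\varepsilon_n)$.

By \eqref{letters}, two consecutive points of $\Lambda_n$ can carry the same
letter only if one of them lies in $\Lambda_{n+1}$ and the letter is $1$ or
$\ell-1$. If $y_n$ belonged to such a pair, we would have
$\omega(y_n)=\omega(y_{n+1})\in\R$. Therefore, for large $n$, the letters at
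$y_n\pm L_n$ differ from $\omega(y_n)=q_n$. By \eqref{nonres},
$a_n(y_n\pm L_n)=O(\varepsilon_n)$.

On the interval $I_n=[y_n-L_n,y_n+L_n]$ the sum \eqref{expansion} reduces to
the terms indexed by $y_n$ and $y_n\pm L_n$. The first of them is supported in
$I_n$. Thus
$$
\|\psi\|_{\ell^2(I_n)}=|\alpha_n|+O(\varepsilon_n)=\alpha+O(\varepsilon_n).
$$
The interval $I_n$ contains $[y-L_n/2,y+L_n/2]$ and is contained in
$[-2L_n,2L_n]$. It follows that $\|\psi\|=\alpha$ and that \eqref{tail} holds.
\end{proof}

By Lemma~\ref{chain}(3), the series $\sum\theta_n^2$ diverges if $\omega$ is
resonant, and $\sum\theta_n$ converges if it is not. The two propositions
therefore leave no gap.

\begin{coro}
\label{criterion}
Let $0<|t|\leq t_*$. A nonzero tempered solution of $J_\omega(t,e)\psi=0$
belongs to $\ell^2$ if and only if $\omega$ is not resonant.
\end{coro}

\begin{theo}
\label{main}
Let $\lambda\geq1/t_*$ and $\omega\in\Omega$.
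\begin{enumerate}
\item If $\omega$ is not resonant, then $H_\omega$ has pure point spectrum.
\item If $\omega$ is resonant, then $H_\omega$ has purely singular continuous
spectrum.
\end{enumerate}
\end{theo}

\begin{proof}
In the first case, (S2) and Corollary~\ref{criterion} show that $\mu$-almost
every $E$ is an eigenvalue. There are only countably many eigenvalues, so
$\mu$ is atomic. In the second case there is no eigenvalue, by
Corollary~\ref{criterion}, since an eigenfunction is tempered. There is no
absolutely continuous part by (S1).
\end{proof}

\section{Examples}
\label{examples}

We assume $\lambda\geq1/t_*$. To $\omega\in\Omega$ we associate the
$\ell$-adic integer $z=z(\omega)$ such that
$$
\Lambda_n=\{x:x+z\equiv0\bmod L_n\}\quad\text{for all }n.
$$
The map $z$ is continuous and turns the shift into the addition of $1$. So it
is onto, and it sends the unique invariant probability measure of $\Omega$ to
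the Haar measure. By \eqref{letters}, $\omega(x)$ is the lowest nonzero digit
of $x+z$ in base $\ell$, unless $x+z=0$. For $y=0$, the numbers $d_n$ of
\eqref{digits} are the digits of the expansion $z=\sum d_n\ell^n$ with
$|d_n|\leq k$.

\subsection{Example 1: A fixed point}

Let $\ell=7$, so that $\zeta(a)=a123456$ and $v=(1,2,3,18,19,20)$. The word
$63$ belongs to the language, and
$\omega=\lim\zeta^n(6)\,.\,\zeta^n(3)$ is a two-sided fixed point of $\zeta$.
For $y=0$ we have $y_n=0$ and $\omega(y_n)=3\notin\R$ for all $n$. Hence
$H_\omega$ has pure point spectrum.

\subsection{Example 2: Four letters}

Let $\ell=5$, so that $\zeta(a)=a1234$ and $v=(1,2,13,14)$. Here $\R=\A$, and
$\omega$ is not resonant exactly when $d_n\neq0$ and $d_n\neq d_{n+1}$ for all
large $n$. This is the case for $z=\sum(-5)^n=1/6$. The corresponding sequence
is
$$
\omega(x)=\frac{6x+1}{5^{\nu(x)}}\bmod5,
$$
where $5^{\nu(x)}$ is the largest power of $5$ dividing $6x+1$. Again
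$H_\omega$ has pure point spectrum.

\medskip

In both examples the eigenfunctions decay faster than any power. Indeed, by
Lemma~\ref{chain}(2) and the proof of Lemma~\ref{invariance}, for large $n$ we
have $q_n=3$ in Example~1 and $q_n\in\{1,4\}$ in Example~2.
Proposition~\ref{step}(1) gives $t_{n+1}=O(t_n^2)$, and so
$|t_n|\leq\exp(-c2^n)$ for large $n$. By \eqref{tail}, each eigenfunction
satisfies
$$
|\psi(x)|\leq C\exp\bigl(-c|x|^{\log2/\log\ell}\bigr)
$$
for some $C,c>0$.

\subsection{Example 3: The size of the two classes}

If the digits $d_n$ are nonzero and consecutive digits are distinct, then
$\omega$ is not resonant. These conditions define a set of $\ell$-adic
integers of Hausdorff dimension $\log(\ell-2)/\log\ell$, which tends to the
full dimension $1$ as $\ell\to\infty$. The non-resonant sequences also form an
invariant set, which is dense by minimality.

On the other hand, $\omega$ is resonant if $d_n=d_{n+1}=1$ infinitely often.
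This happens on a dense $G_\delta$ of full measure. To summarize:

\begin{itemize}
\item For almost every $\omega$, and for generic $\omega$, the spectrum of
$H_\omega$ is purely singular continuous.
\item For an uncountable dense set of $\omega$ it is pure point.
\end{itemize}

\section{Arbitrary coupling}
\label{anycoupling}

At the bottom of the spectrum the hopping term becomes small whatever its
initial value.

\begin{theo}
\label{edge}
For every $\lambda>0$ there is an open interval $I$ containing $\min\Sigma$
with the following property. In $I$, the spectrum of $H_\omega$ is pure point
if $\omega$ is not resonant, and purely singular continuous if $\omega$ is
resonant. In particular $H_\omega$ has infinitely many eigenvalues for every
non-resonant $\omega$ and every $\lambda>0$.
\end{theo}

\begin{proof}
Let $t_0=1/\lambda$ and $e_0=(\min\Sigma)/\lambda$, so that
$J_\omega(t_0,e_0)\geq0$.

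Suppose that $J_\omega(t,e)\geq0$ with $t\neq0$. Then $B(t,e)\geq0$. A vector
$w$ in the kernel of $B$, extended by zero, satisfies
$\langle w,J_\omega(t,e)w\rangle=0$. It is therefore a finitely supported
solution, and so $w=0$. Hence $B$ is positive definite and $(t',e')$ is
defined. For finitely supported $\varphi$ and
$\psi=\sum\varphi(x)f(\cdot-x)$, Lemma~\ref{decimation} gives
$$
\langle\varphi,J_{\omega'}(t',e')\varphi\rangle
=\langle\psi,J_\omega(t,e)\psi\rangle\geq0 .
$$

By induction all the iterates $(t_n,e_n)$ are defined, and the matrices
$B(t_n,e_n)$ are positive definite. In particular $e_n<v_1=1$. A positive
definite matrix satisfies $G_{11}\geq1/B_{11}$ and $G_{mm}>0$. So by
\eqref{RG} the sequence $(e_n)$ increases, and
$$
e_{n+1}-e_n\geq\frac{t_n^2}{1-e_n}\geq\frac{t_n^2}{1-e_0}.
$$
Thus $\sum t_n^2\leq(1-e_0)^2$, and we can fix $n$ with $|t_n|<t_*$.

By continuity there is an open interval $I\ni\min\Sigma$ such that, for
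$E\in I$, the first $n$ iterates of $(1/\lambda,E/\lambda)$ are defined and the
last one satisfies $0<|t_n|<t_*$. The sequence read along $\Lambda_n$ is
resonant if and only if $\omega$ is. By Lemma~\ref{decimation} and
Corollary~\ref{criterion}, a nonzero tempered solution of
$H_\omega\psi=E\psi$ with $E\in I$ is in $\ell^2$ if and only if $\omega$ is
not resonant. The alternative follows from (S1) and (S2), as in
Theorem~\ref{main}. In the pure point case the eigenvalues are dense in
$\Sigma\cap I$, which is infinite because $\Sigma$ is a Cantor set.
\end{proof}

\section{Questions}

At large coupling our eigenvalues occur only for a set of $\omega$ of measure
zero. Is there a primitive substitution, or a linearly recurrent subshift, for
which $H_\omega$ has eigenvalues almost surely? In our examples this is
prevented by the repetition of a letter at nearby points of $\Lambda_n$. Can
four letters be replaced by two? Finally, does the alternative of
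Theorem~\ref{main} hold on the whole spectrum when $\lambda$ is small, or can
the two spectral types coexist for a single $\omega$?

\end{document}
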